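\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand\G{\boldsymbol G}
\newcommand\SI{\boldsymbol\sigma}
\newcommand\TT{\mathbb T}
\newcommand\eps{\varepsilon}
\newcommand\E{\mathrm E}
\newcommand\pr{\mathrm P}
\newcommand\BP{\mathrm{BP}}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\RR{\mathbb R}
\newcommand\av[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Belief Propagation and the communication complexity of inference on random factor graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
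The cavity method predicts that no efficient algorithm recovers the ground truth of a sparse planted factor graph more accurately than Belief Propagation with a vanishing amount of side information [Decelle et al., Phys.\ Rev.\ E 2011]. We prove this unconditionally when efficiency is measured by communication or by streaming memory. The result covers every planted Poisson factor graph model with positive weights and bounded average degree. If the constraints are dealt out to a large number of players, then Belief Propagation needs $O(n)$ bits of communication. We show that any improvement on it needs $\Omega(n\ln n)$ bits, a constant fraction of the entire input, regardless of the number of rounds and of the players' computing power. In particular, the communication complexity of community detection in the sparse stochastic block model with few revealed labels has a phase transition exactly at the Kesten--Stigum threshold.
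\end{abstract}

\maketitle

\section{Introduction}

\subsection{Belief Propagation on planted factor graphs}
Community detection, noisy parity equations and planted constraint satisfaction all fit into the following model~\cite{CKPZ,ZK}. Fix a finite set $\Omega$ of spins with a strictly positive probability distribution $p$, an integer $k\ge2$, a finite set $\Psi$ of weight functions $\psi:\Omega^k\to(0,\infty)$ with a probability distribution $\rho$, and a real $d>0$. The variable nodes are $1,\ldots,n$. The {\em ground truth} $\SI\in\Omega^n$ has independent entries with law $p$. Given $\SI$, the factor graph $\G$ receives, independently for each $\psi\in\Psi$ and each $k$-tuple of variables,
$$\mathrm{Po}\left(\frac{d\rho_\psi}{kn^{k-1}}\,\psi(\SI_{v_1},\ldots,\SI_{v_k})\right)$$
constraint nodes $a$ with weight function $\psi_a=\psi$ and neighborhood $\partial a=(v_1,\ldots,v_k)$. In addition, each variable is a {\em seed} with probability $\eps\in[0,1)$ independently. We write $\cS$ for the list of the seeds and their spins. The task is to estimate $\SI$ from $\G$ and $\cS$.

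A variable with spin $\omega$ has asymptotic expected degree
$$\bar d(\omega)=\frac dk\sum_{\psi\in\Psi}\rho_\psi\sum_{i=1}^k\ \sum_{\tau\in\Omega^k:\,\tau_i=\omega}\psi(\tau)\prod_{s\ne i}p(\tau_s).$$
Let $h_v(\omega)=\mathbf 1\{\omega=\SI_v\}$ if $v$ is a seed and $h_v(\omega)=p(\omega)e^{-\bar d(\omega)}$ otherwise, and let $\partial v$ be the set of constraints at $v$. {\em Belief Propagation} starts from the messages $\mu^0_{a\to v}\propto\bar d$ and iterates
\begin{equation}\label{eqBP}
\mu^{r+1}_{a\to v}(\omega)\propto\sum_{\tau\in\Omega^{\partial a}:\,\tau_v=\omega}\psi_a(\tau)\prod_{u\in\partial a\setminus v}h_u(\tau_u)\prod_{b\in\partial u\setminus a}\mu^r_{b\to u}(\tau_u),
\qquad \mu_v^r\propto h_v\prod_{a\in\partial v}\mu^r_{a\to v}.
\end{equation}
We measure the quality of a posterior distribution by a continuous convex function $\Phi$ on the probability distributions on $\Omega$. For instance, $\Phi(\mu)=\max_\omega\mu(\omega)$ is the probability of guessing the spin correctly. Set
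$$\BP_\Phi(\eps)=\lim_{r\to\infty}\lim_{n\to\infty}\frac1n\sum_{v=1}^n\E\,\Phi(\mu^r_v),\qquad \BP_\Phi(\eps+)=\lim_{\eps'\searrow\eps}\BP_\Phi(\eps').$$
These limits exist and $\BP_\Phi$ is non-decreasing (see Section~\ref{SecPre}). Hence the two quantities agree for all but countably many $\eps$.

In many models the true posterior marginals are better than $\BP_\Phi(\eps+)$. Physicists call this the {\em hard phase} and predict that the extra accuracy is out of reach of efficient algorithms~\cite{DKMZ,ZK}. For polynomial time algorithms such a statement would separate complexity classes. We prove it for two other standard resources.

\subsection{Communication}
Suppose that each constraint node is handed to one of $L$ players uniformly and independently, and that all players know $\cS$. In a {\em protocol} the players write bits on a common blackboard. The contents of the board and $\cS$ determine who writes next. The bit written may be any function of that player's constraints, the board, $\cS$ and random coins. The final contents of the board form the {\em transcript} $\Pi$, and the {\em length} of the protocol is the maximum number of bits written. Neither the number of rounds nor the computations of the players are restricted.

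Our main result says that a short transcript is no more informative about a spin than Belief Propagation. This remains true for an observer who knows all the other spins.

\begin{theorem}\label{ThmMain}
For any $\Omega,p,k,\Psi,\rho,d$, any $\eps\in[0,1)$, any continuous convex $\Phi$ and any $\eta>0$ there exist $c,L_0,n_0>0$ such that the following holds for all $n\ge n_0$ and $L\ge L_0$. Every protocol of length at most $cn\ln n$ satisfies
\begin{equation}\label{eqMain}
\frac1n\sum_{v=1}^n\E\,\Phi\bigl(\pr[\SI_v=\,\cdot\mid\Pi,\cS,(\SI_u)_{u\ne v}]\bigr)\le\BP_\Phi(\eps+)+\eta.
\end{equation}
\end{theorem}

A lower bound on $L$ is necessary, since otherwise a single player may hold enough constraints to solve the problem alone. The order $n\ln n$ is best possible, since $O(n\ln n)$ bits suffice to write down $\G$ with high probability.

To phrase the result in terms of estimators, fix a finite set $\mathcal A$ and a function $w:\Omega\times\mathcal A\to\RR$. The {\em score} of an estimate $\hat\sigma\in\mathcal A^n$, computed from $\Pi$ and $\cS$, is $n^{-1}\sum_v\E\,w(\SI_v,\hat\sigma_v)$. Write $\BP_w=\BP_\Phi$ for $\Phi(\mu)=\max_{\alpha\in\mathcal A}\sum_\omega\mu(\omega)w(\omega,\alpha)$. Let $\mathrm{OPT}_w$ be the limit inferior of the best score attainable with full knowledge of $\G$ and $\cS$.

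\begin{corollary}\label{CorComm}
If $b<\BP_w(\eps)$, then for any fixed $L$ a protocol of length $O(n)$ attains score at least $b$. If $\BP_w(\eps+)<b<\mathrm{OPT}_w$, then for any sufficiently large fixed $L$ the shortest protocol with score at least $b$ has length $\Theta(n\ln n)$.
\end{corollary}

\subsection{Streaming}
A {\em streaming algorithm} makes $P$ passes over the constraints, which are arranged once in a uniformly random order. It keeps $S$ bits of memory from one constraint to the next. It has free access to $\cS$ and to random bits, and it writes each entry of its estimate once to a write-only tape.

\begin{corollary}\label{CorStream}
Any score $b<\BP_w(\eps)$ can be attained with $P=O(1)$ and $S=O(n)$. Any streaming algorithm that attains a score $b>\BP_w(\eps+)$ has $PS=\Omega(n\ln n)$.
\end{corollary}

\subsection{The Kesten--Stigum threshold}
The {\em stochastic block model}, in its Poisson version, is the case $k=2$, $\Psi=\{\psi\}$ with $\psi$ symmetric and $\sum_{\omega'}\psi(\omega,\omega')p(\omega')=1$ for all $\omega$. Let $\lambda$ be the second largest absolute value of an eigenvalue of the stochastic matrix $(\psi(\omega,\omega')p(\omega'))$. The conjectured algorithmic threshold is $d\lambda^2=1$~\cite{DKMZ}. We write $I$ for mutual information.

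\begin{corollary}\label{CorKS}
In the stochastic block model the following statements hold.
\begin{enumerate}[(i)]
\item If $d\lambda^2>1$, then there is $\eta>0$ such that for any $\eps>0$ and any fixed $L$ some protocol of length $O(n)$ satisfies $\sum_vI(\SI_v;\Pi,\cS)\ge\eta n$ for large $n$.
\item If $d\lambda^2<1$, then for any $\eta>0$ there are $\eps_0,c,L_0>0$ such that for $\eps\le\eps_0$, $L\ge L_0$ and large $n$ every protocol of length at most $cn\ln n$ satisfies $I(\SI;\Pi,\cS)\le\eta n$.
\end{enumerate}
The conclusion of (ii) also holds for noisy $k$-XOR with $k\ge3$, at every density $d$ and every positive noise level.
\end{corollary}

Here noisy $k$-XOR means $\Omega=\{\pm1\}$ and $\Psi=\{1\pm\beta\tau_1\cdots\tau_k\}$ with $0<\beta<1$ and $p,\rho$ uniform. With five or more communities there are block models in which recovery is information-theoretically possible below the Kesten--Stigum threshold~\cite{AS,BMNN}. For these, Corollary~\ref{CorKS} establishes an unconditional gap between what the input contains and what a short protocol can extract.

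\subsection{Discussion and related work}
The starting point of this paper is the theorem of Coja-Oghlan and Perkins~\cite{CP} that replica symmetry of the Gibbs measure, i.e., approximate independence of typical spins, implies the Belief Propagation equations. We let spins and constraints trade places. Given the ground truth and the transcript, the unknown object is the factor graph. Its conditional distribution can be made replica symmetric at a negligible cost. As a consequence, every short protocol carries a family of messages that satisfy (\ref{eqBP}) as an {\em inequality}: they are no more informative than their own update.

Earlier evidence for the hard phase comes mostly from algorithms of a prescribed form. Belief Propagation is optimal among local algorithms, and its version with vanishing side information is studied in~\cite{EM,KMS}. Low-degree polynomials~\cite{HS,SW} and the local statistics hierarchy~\cite{BMR} fail below the Kesten--Stigum threshold. In dense Gaussian models approximate message passing is optimal among first order methods~\cite{CMW} and, under a stability condition, among polynomials of degree $o(n)$~\cite{FJSW}. Wu et al.~\cite{Wu} analyze {\em local} streaming algorithms for the block model, and Jain et al.~\cite{JKLM} study messages of bounded length on trees. Theorem~\ref{ThmMain} imposes no form on the algorithm, and it needs no symmetry, convexity or stability assumption on the model.

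There is a substantial literature on communication and memory lower bounds in statistics, including~\cite{BGMNW,DH,GHPS,Raz}. The closest bounds for sparse instances that we know of concern streaming algorithms for constraint satisfaction~\cite{FMW,KK,STV}. They apply to memory at most linear in $n$, which is the amount that Belief Propagation itself uses. We are not aware of an earlier lower bound for unrestricted protocols that matches the accuracy of Belief Propagation.

The proof borrows several standard tools. These are the rectangle property of protocols~\cite{KN}, the pinning argument of~\cite{Mont,RT} (see also~\cite{CKPZ}), an entropy derivative in the style of the area theorem~\cite{MMU}, Birkhoff's contraction coefficient~\cite{Seneta}, and the reduction of very sparse graphs by deleting long paths of nodes of degree two~\cite{GGH}. The tree computations in Section~\ref{SecCor} are versions of classical ones~\cite{JM,KS}.

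The results have three limitations. They do not bound the running time of algorithms that store the whole input. They concern estimation rather than testing. Finally, the positivity of the weights is used throughout, so hard constraints are not covered.

\subsection{Outline}
Section~\ref{SecPre} collects notation and basic facts. In Section~\ref{SecStab} we show that the limit of Belief Propagation is linearly stable for almost every $\eps$. Section~\ref{SecProt} attaches messages to a transcript and measures how much they add to Belief Propagation. This surplus starts near zero and grows in small steps, and iterating (\ref{eqBP}) cannot reduce it by more than a constant factor. In Section~\ref{SecMain} we prove that iterating (\ref{eqBP}) does reduce any small surplus by a large factor. Hence the surplus never builds up, which yields Theorem~\ref{ThmMain}. The corollaries are derived in Section~\ref{SecCor}.

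\section{Preliminaries}\label{SecPre}

The letter $C$ denotes constants that depend only on the model, including $\eps$, and may change from line to line. For $x\in\RR^\Omega$ we let $|x|=\max x-\min x$. This is a norm on $\RR^\Omega$ modulo constants, which is where logarithms of messages live. Functions of vectors are taken entrywise.

\begin{fact}[{Birkhoff; see~\cite[Chapter 3]{Seneta}}]\label{FactB}
For a matrix $M$ with positive entries let
$$\kappa(M)=\tanh\left(\frac14\max_{\omega_1,\ldots,\omega_4}\ln\frac{M(\omega_1,\omega_2)M(\omega_3,\omega_4)}{M(\omega_1,\omega_4)M(\omega_3,\omega_2)}\right).$$
If $W\ne0$ is a non-negative diagonal matrix, then $x\mapsto\ln(MWe^x)$ is $\kappa(M)$-Lipschitz with respect to $|\cdot|$. Moreover, $\kappa(MWM')\le\kappa(M)\kappa(M')$.
\end{fact}

We also use the entropy inequality: if $X'$ is a copy of $X$ that is independent of $Y$, then
\begin{equation}\label{eqDV}
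\E f(X,Y)\le I(X;Y)+\E\ln\E\bigl[e^{f(X',Y)}\mid Y\bigr].
\end{equation}

An {\em edge} is a pair $e=(a,v)$ with $v\in\partial a$. Its {\em head} is $v(e)=v$, and we write $\mu_e=\mu_{a\to v}$. (On average $O(1)$ constraints contain a variable twice. For these, each occurrence counts as an edge.) The edge $f=(b,u)$ is a {\em predecessor} of $e=(a,v)$, in symbols $f\prec e$, if $u\in\partial a\setminus v$ and $b\ne a$. If $f=e_0\prec\cdots\prec e_i=e$, then $f$ lies $i$ steps {\em upstream} of $e$. For families indexed by edges we put
$$\|x\|^2=\frac1n\sum_e|x_e|^2,\qquad\av{X}=\frac1n\E\sum_eX_e.$$
The {\em distance} of two variables is the least number of constraint nodes on a path between them. The {\em ball} of radius $r$ around $v$ consists of the variables at distance at most $r$ and the constraints adjacent to variables at distance less than $r$. Its number of nodes is $N_r(v)$.

Let $\TT$ be the following Galton--Watson tree. The root $o$ has a spin drawn from $p$. For each $\psi$, each position $i$ and each $\tau\in\Omega^k$ with $\tau_i=\omega$, a variable with spin $\omega$ has $\mathrm{Po}(\frac dk\rho_\psi\psi(\tau)\prod_{s\ne i}p(\tau_s))$ child constraints with weight $\psi$ in which it occupies position $i$. Their other variables are new and have the spins prescribed by $\tau$. Seeds are chosen as in $\G$. The following is standard.

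\begin{fact}\label{FactLocal}
For fixed $r$ the ball of radius $r$ around a given variable of $\G$, with its spins and seeds, converges in total variation to the ball around $o$ in $\TT$. All moments of its size are bounded in $n$. Moreover, there is $D\ge2$ such that $\E[N_r(o)^q]\le C_qD^{qr}$ for all $q,r\ge1$.
\end{fact}

On $\TT$ the vector $\mu_o^r$ is the posterior of $\SI_o$ given the ball of radius $r$, its seeds and the degrees of its variables. Indeed, the factors $e^{-\bar d}$ and $\bar d$ in (\ref{eqBP}) are those of the Poisson offspring law. By martingale convergence all messages on $\TT$ converge almost surely as $r\to\infty$. Thus $\BP_\Phi(\eps)=\E\,\Phi(\mu_o^\infty)$. By Jensen's inequality this quantity is non-decreasing in $\eps$ and at least $\E\,\Phi(\mu_o^r)$ for every $r$.

Finally, we need to know that small subgraphs of $\G$ are close to forests. In the next lemma $\G$ is viewed as a bipartite graph, and lengths count the edges of that graph.

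\begin{lemma}\label{LemForest}
There is $C_0$ such that for any fixed $j\ge1$ the following holds with probability tending to one. Let $\Gamma$ be any subgraph of $\G$ with at most $e^{-C_0j}n$ nodes and no cycle of length at most $20j$. Then $\Gamma$ can be turned into a forest by deleting a set of edges no two of which are joined in $\Gamma$ by a path of length at most $4j$.
\end{lemma}
\begin{proof}
The expected number of sets of $x$ variables and $y$ constraints that span at least $z$ edges is at most $\binom nx\frac{(Cn)^y}{y!}2^{ky}(x/n)^z$. Hence the expected number of sets of $s$ nodes that span more than $(1+\frac1{40j})s$ edges is at most $(C(s/n)^{1/(40j)})^s$. If $C_0$ is large, then the sum over $1\le s\le e^{-C_0j}n$ tends to zero. Assume that no such set exists.

Then every connected subgraph of $\Gamma$ with minimum degree at least two contains $12j$ consecutive nodes of degree two. For a cycle this is clear. Otherwise the subgraph consists of $z$ paths that join at most $2z/3$ nodes of degree at least three. If each of these paths had fewer than $12j$ interior nodes, then there would be $s\le12jz$ nodes and at least $s+z/3\ge(1+\frac1{36j})s$ edges, which is impossible.

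We can therefore dismantle $\Gamma$ by repeatedly removing either a node of degree at most one or $12j$ consecutive nodes of degree two. In the second case we mark the middle edge of the removed path. Deleting the marked edges from $\Gamma$ leaves a forest, because then the same process only ever needs to remove nodes of degree at most one. Neither kind of step destroys a path of length at most $12j$ between two remaining nodes. Moreover, when an edge is marked, every path from it to a node that survives the step has length at least $6j$. Hence the marked edges are as far apart as claimed.
\end{proof}

\section{Stability}\label{SecStab}

Consider a path $u=u_0,a_1,u_1,\ldots,a_i,u_i=v$ in a tree-like part of $\G$ or in $\TT$. Follow the computation of the messages $\mu^{r+s}_{a_s\to u_s}$ for $s=1,\ldots,i$, and regard all messages that enter the path from the side as fixed. Then $\mu^{r+i}_{a_i\to v}$ is proportional to the image of $h_u\prod_{b\in\partial u\setminus a_1}\mu^r_{b\to u}$ under a matrix
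\begin{equation}\label{eqM}
M=M_iW_{i-1}M_{i-1}\cdots W_1M_1.
\end{equation}
Here $M_s$ is obtained from $\psi_{a_s}$ by averaging over the variables off the path. The diagonal matrix $W_s$ collects $h_{u_s}$ and the side messages at $u_s$. Put
$$\kappa^r(u,v)=\kappa(M),\qquad\kappa^r(u,u)=1,\qquad\chi^r_i(u)=\sum_{v\text{ at distance }i\text{ from }u}\kappa^r(u,v)^2.$$
Whatever the side messages are, the entries of $M_s$ lie between the smallest and the largest value of a weight function. Hence there is a constant $\theta\in(0,1)$ such that $\kappa(M_s)\le\theta$ and $\kappa^r(u,v)\le\theta^i$. On $\TT$ we denote the limits as $r\to\infty$ by $\kappa(u,v)$ and $\chi_i(u)$.

\begin{proposition}\label{PropStab}
For almost every $\eps\in(0,1)$ there is $\gamma\in[\theta,1)$ such that $\E[\chi_i(o)^q]\le C_q\gamma^{qi}$ for all integers $q\ge1$ and $i\ge0$.
\end{proposition}
\begin{proof}
Consider the conditional entropy of $\SI_o$ given the ball of radius $r$, its degrees and its seeds. Its derivative in $\eps$ is $-\E\sum_uI^r_u$, where $I_u^r$ is the mutual information of $\SI_o$ and $\SI_u$ under the posterior in which a possible seed at $u$ is ignored. The entropy lies in $[0,\ln|\Omega|]$. Integrating over $\eps$ and letting $r\to\infty$, we obtain from Fatou's lemma that $\E\sum_uI_u^\infty<\infty$ for almost every $\eps$. Fix such an $\eps$.

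Let $u\ne o$. Suppose that $o$ is not a seed and that neither $o$ nor $u$ has a neighbor off the path between them. Then the posterior of $(\SI_u,\SI_o)$ in the definition of $I_u^\infty$ is proportional to $(pe^{-\bar d})(\omega)M(\omega,\omega')(pe^{-\bar d})(\omega')$. All its entries are at least $1/C$, because the outer factors in (\ref{eqM}) have entries of bounded ratio. Pinsker's inequality therefore gives $I_u^\infty\ge\kappa(o,u)^2/C$. Now $\kappa(o,u)$ depends only on the path and on the branches attached to its interior. Given these and the spins, the Mecke formula for Poisson processes shows that our supposition holds with probability $(1-\eps)e^{-\bar d(\SI_o)-\bar d(\SI_u)}\ge1/C$. Hence $\sum_i\E\chi_i(o)<\infty$.

Let $A_q(i)=\max_\omega\E[\chi_i(o)^q\mid\SI_o=\omega]$. Choose $\ell\ge1$ and $\gamma_0\in[\theta,1)$ with $A_1(\ell)\le\gamma_0^\ell$. By Fact~\ref{FactB},
$$\chi_{\ell+i}(o)\le\sum_{u\text{ at distance }\ell\text{ from }o}\kappa(o,u)^2X_u,$$
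where $X_u$ is $\chi_i(u)$ computed in the subtree of $u$. Given the first $\ell$ generations and their spins, these subtrees are independent, and $\kappa(o,u)$ does not depend on the subtree of $u$. Expand the $q$th power, and bound $\kappa$ by one in all terms that involve more than one $u$. This gives
$$A_q(\ell+i)\le\theta^{2\ell(q-1)}A_1(\ell)A_q(i)+C_q\max\prod_sA_{q_s}(i),$$
where the maximum is over the ways of writing $q=\sum_sq_s$ with at least two positive parts. For $q=1$ the second term is absent. The coefficient of $A_q(i)$ is at most $\gamma_0^{q\ell}$. Induction on $q$ now yields the assertion for any $\gamma\in(\gamma_0,1)$.
\end{proof}

\section{The messages of a protocol}\label{SecProt}

\noindent{\em In this section we fix a deterministic protocol that writes exactly $N=\lfloor n\ln n/L\rfloor$ bits. Each constraint goes to player $l\in\{1,\ldots,L\}$ with a probability $\pi_l\in[1/(2L),2/L]$. We also fix integers $R,j\ge1$ and a real $\delta>0$. The symbol $o(1)$ refers to the limit $n\to\infty$ followed by $L\to\infty$, uniformly over protocols and over the $\pi_l$.}

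\medskip
Because balls have bounded moments, an error on an $o(1)$ fraction of the edges affects an $o(1)$ fraction of the balls of any fixed radius. We use this without further comment.

\subsection{Rectangles}
Before the protocol starts we make some additional information public. First, each player $l$ announces the degree $d_l(v)$ of every variable $v$ in his input $\G_l$. Second, independently for each player we draw a number uniformly from $\{0,\ldots,\lceil\sqrt n\rceil-1\}$ and then that many independent uniform variables, his {\em pins}. The player reveals all his constraints at his pins. The protocol itself ignores this information.

Let $\cF_t$ be generated by $\cS$, the degrees, the pins with their constraints, and the first $t$ bits. Let $\cR_{l,t}$ be the set of inputs that are consistent with everything player $l$ has revealed by time $t$. Given the seeds and the positions of the pins, an atom of $\cF_t$ is the event that $\G_l\in\cR_{l,t}$ for all $l$. Moreover,
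$$\pr[\G_l=G\mid\SI=\sigma]=c_l(G)\,e^{-\pi_l\Lambda(\sigma)}\prod_{a\in G}\psi_a(\sigma),$$
where $\Lambda(\sigma)$ is the expected number of constraints given $\sigma$, and $c_l(G)$ does not depend on $\sigma$. Set
$$Z_{l,t}(\sigma)=\sum_{G\in\cR_{l,t}}c_l(G)\prod_{a\in G}\psi_a(\sigma).$$
Three properties are immediate. The inputs are independent given $\SI$ and $\cF_t$. Each bit changes $Z_{l,t}$ only for the player who writes it. And $Z_{l,t}(\sigma)$ depends only on those $\sigma_v$ with $d_l(v)>0$.

An edge $e=(a,v)$ owned by player $l$ is {\em simple} if $d_l(v)=1$. On average all but $O(n/L)$ edges are simple. We index simple edges by the pairs $(l,v)$, so that the index set is $\cF_0$-measurable. Write $\SI^{v\gets\omega}$ for $\SI$ with the spin of $v$ replaced by $\omega$. For a simple edge we define
\begin{equation}\label{eqNu}
\varphi_e(\omega)=\frac{\psi_a(\SI^{v\gets\omega})}{\psi_a(\SI)},\qquad
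\nu^t_e(\omega)=\frac{Z_{l,t}(\SI^{v\gets\omega})}{Z_{l,t}(\SI)}=\E[\varphi_e(\omega)\mid\SI,\cF_t].
\end{equation}
For other edges we let $\nu_e^t=\bar d$. These are the messages of the protocol. Their entries lie in $[1/C,C]$.

\begin{lemma}\label{LemZero}
We have $\av{|\ln\nu^0-\ln\bar d\,|}=o(1)$.
\end{lemma}
\begin{proof}
Fix $l$ and a spin $\omega'$. Consider the variables $v$ with $d_l(v)=1$ and $\SI_v=\omega'$ that occur in none of the constraints revealed at the pins of player $l$. The set $\cR_{l,0}$ is invariant under permutations of these variables. Hence they all have the same message $\nu^0$, and it equals the conditional expectation of the average of their vectors $\varphi$. By the law of large numbers this average converges in probability to $\bar d/\bar d(\omega')$.
\end{proof}

\subsection{Replica symmetry}
The message $\nu^t_{a\to v}$ is a function of $\SI$. The next proposition shows that it hardly depends on the spins of $\partial a$. Let $\tilde\nu^t_{a\to v}$ be defined by the ratio in (\ref{eqNu}), but with the spins of all variables of $\partial a\setminus v$ first replaced by one fixed spin. For edges that are not simple let $\tilde\nu^t=\nu^t$.

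\begin{proposition}\label{PropRS}
For any random time $T\in\{0,\ldots,N\}$ we have $\av{|\ln\tilde\nu^T-\ln\nu^T|}=o(1)$.
\end{proposition}
\begin{proof}
Fix $t$ and $l$, and condition on $\SI$, $\cS$, the degrees and the first $t$ bits. Let $\varphi_v=\varphi_{(l,v)}$ if $d_l(v)=1$, and let $\varphi_v$ be constant otherwise. This variable takes at most $C$ values. Let $u_1,u_2,\ldots$ be independent uniform variables, and let $\mathsf h_s$ be the conditional entropy of $\varphi_v$ given the constraints of player $l$ at $u_1,\ldots,u_s$. Then $\sum_{s\ge0}(\mathsf h_s-\mathsf h_{s+k-1})\le C$. Now average over the number of pins. Given the pins, the mutual information between $\varphi_v$ and the constraints at $k-1$ further random variables is then at most $C/\sqrt n$.

Let $(v_1,\ldots,v_k)$ be a uniformly random tuple. By the chain rule and Pinsker's inequality, the law of $(\varphi_{v_1},\ldots,\varphi_{v_k})$ given $\SI$ and $\cF_t$ has expected total variation distance at most $Cn^{-1/4}$ from the product of its marginals.

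Call a tuple of distinct variables with $d_l(v_1)=\cdots=d_l(v_k)=1$ {\em bad} for $l$ at time $t$ if for some $\tau\in\Omega^k$
\begin{equation}\label{eqBad}
\left|\frac{Z_{l,t}(\SI^{v_1\gets\tau_1,\ldots,v_k\gets\tau_k})}{Z_{l,t}(\SI)}-\prod_{i=1}^k\nu^t_{(l,v_i)}(\tau_i)\right|>n^{-1/8}.
\end{equation}
The ratio is the conditional expectation of a bounded variable. That variable equals $\prod_i\varphi_{v_i}(\tau_i)$ unless two of the $v_i$ share a constraint of $\G_l$, which happens for at most $Cn^{k-1}$ of these tuples. Thus the expected number of bad tuples is at most $Cn^{k-1/8}$. Call player $l$ {\em irregular} at time $t$ if he has more than $n^{k-1/16}$ bad tuples. This has probability at most $Cn^{-1/16}$. Under our conditioning these events are independent for different players. So the probability that $32$ players are irregular at time $t$ is $O_L(n^{-2})$. By a union bound over $t$, with probability $1-o(1)$ fewer than $32$ players are irregular at time $T$. They own $O(n/L)$ edges.

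Let $B$ be the set of tuples that are bad at time $T$ for some regular player, so that $|B|\le Ln^{k-1/16}$. Let $X$ be the number of constraints $a$ with $\partial a\in B$. We now condition only on $\SI$, $\cS$ and the positions of the pins. Then $B$ is determined by the degrees, the constraints at the pins and the string of the first $T$ bits. These data have entropy at most $N+O_L(n)$. In an independent copy of $\G$, the number of constraints with $\partial a\in B$ is Poisson with mean at most $CLn^{15/16}$. Hence (\ref{eqDV}) gives
$$\frac{\ln n}{16}\,\E X\le N+O_L(n)+n^{1/16}\cdot CLn^{15/16}.$$
Thus $\E X\le16n/L+O_L(n/\ln n)$.

In summary, for all but an $o(1)$ fraction of the constraints $a$, all edges of $a$ are simple and the tuple $\partial a$ is not bad for its owner at time $T$. For these constraints the failure of (\ref{eqBad}) implies $|\ln\tilde\nu^T_{a\to v}-\ln\nu^T_{a\to v}|\le Cn^{-1/8}$.
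\end{proof}

\subsection{A stopping time}
Let $\hat\mu^{r,t}$ be the result of $r$ iterations of (\ref{eqBP}) started from $\nu^t$ instead of $\mu^0$. Define
$$H_e^{r,t}=\ln\hat\mu_e^{r,t}-\ln\mu_e^r,\qquad X_t=\frac1n\sum_e\max_{t'\le t}|H_e^{R,t'}|^2.$$
We always have $|H_e^{r,t}|\le C$. The non-decreasing process $X_t$ is the surplus mentioned in the outline.

We would like to stop when $X_t$ reaches $\delta$. However, this rule would depend on every spin. So we draw $\lceil L^{1/4}\rceil$ independent uniform variables, the {\em witnesses}. Let $\hat X_t$ be the average over the witnesses $v$ of $\sum_{a\in\partial v}\max_{t'\le t}|H^{R,t'}_{a\to v}|^2$. From now on $T$ is the first time at which $\hat X_t\ge\delta$, with $T=N$ if there is no such time.

\begin{lemma}\label{LemStop}
With probability $1-o(1)$ we have $X_T\le3\delta$, and in addition $X_T\ge\delta/2$ or $T=N$.
\end{lemma}
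\begin{proof}
Lemma~\ref{LemZero} gives $\E X_0=o(1)$. A bit written by player $l$ changes $H^{R,t}_e$ only if an edge of that player lies $R$ steps upstream of $e$. With high probability every player owns $O(n/L)$ edges. Hence Cauchy--Schwarz and Fact~\ref{FactLocal} give $\E\max_t(X_{t+1}-X_t)=o(1)$.

Let $t_1$ be the last time with $X_t<\delta/2$, and let $t_2$ be the first time with $X_t\ge2\delta$, if there is one. Both times are independent of the witnesses. By Chebyshev's inequality, $\hat X$ and $X$ differ by less than $\delta/2$ at these two times with probability $1-o(1)$. Since $\hat X$ is non-decreasing, it follows that $T\le t_2$, and that $T>t_1$ or $T=N$.
\end{proof}

\subsection{The cavity argument}
Let $e$ be a simple edge and $r\ge1$. The {\em patch} $P_r(e)$ has as its {\em inner constraints} the constraint nodes of all edges fewer than $r$ steps upstream of $e$, including $e$ itself. Let $U$ be the set of their variables. The edges with head in $U$ that do not belong to an inner constraint are the {\em stubs}. For a variable $v$ we let $P_r(v)$ consist of $v$ and the patches of all edges with head $v$.

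A {\em witness player} is one who owns an edge at a variable within distance $R$ of a witness. We call a patch {\em generic} if the following conditions hold.
\begin{itemize}
\item It is a tree, and $|U|\le\ln n$.
\item Its inner constraints and stubs all have different owners, none of whom is a witness player.
\item The empirical distribution of the spins outside $U$ is within $n^{-1/3}$ of $p$.
\end{itemize}
The expected number of witness players is $O_R(L^{1/4})$. Hence for fixed $r$ all but an $o(1)$ fraction of the patches are generic.

For a given patch let $\cG_t$ be generated by $\cF_t$, the witnesses, the spins outside $U$, and the entire inputs of the witness players and of the owners of inner constraints. The patch and the witness players can be found by an exploration that consults only these inputs and the degrees. In particular, genericity is $\cG_0$-measurable.

\begin{lemma}\label{LemGibbs}
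On the event that the patch is generic, the law of $(\SI_u)_{u\in U}$ given $\cG_t$ agrees, up to a factor $1+o(1)$ that is uniform in $t$, with the distribution proportional to
\begin{equation}\label{eqGibbs}
\prod_{u\in U}h_u(\tau_u)\prod_{a\text{ inner}}\psi_a(\tau)\prod_{f\text{ stub}}\nu_f^t(\tau_{v(f)})\qquad(\tau\in\Omega^U).
\end{equation}
On this event $T$ is a stopping time for $(\cG_t)$, so the same statement holds at time $T$.
\end{lemma}
\begin{proof}
An atom of $\cG_t$ prescribes the seeds, the spins outside $U$ and the inputs of certain players. Of every other player $l$ it requires only that $\G_l\in\cR_{l,t}$. So the conditional weight of a configuration $\sigma$ that is compatible with the prescribed spins is the product of $e^{-\Lambda(\sigma)}\prod_up(\sigma_u)$, the weights $\psi_a(\sigma)$ of the prescribed inputs, and the functions $Z_{l,t}(\sigma)$ of the other players.

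Among the prescribed constraints only the inner ones meet $U$. The owner of a stub $f$ has no other edge in $U$. Therefore his function $Z_{l,t}$ depends on $\tau=(\sigma_u)_{u\in U}$ only through $\tau_{v(f)}$, and it is proportional to $\nu^t_f(\tau_{v(f)})$. The functions of the remaining players do not depend on $\tau$. Finally, $\Lambda(\sigma)/n$ is a fixed polynomial in the empirical distribution of $\sigma$. By Taylor's formula, $\Lambda(\sigma)$ is a constant plus $\sum_{u\in U}\bar d(\tau_u)+o(1)$. This proves (\ref{eqGibbs}).

The variable $\hat X_t$ is determined by $\cF_t$, the witnesses, the inputs of the witness players and the spins of the variables that occur in these inputs. None of these variables lies in $U$. Hence $\hat X_t$ is $\cG_t$-measurable.
\end{proof}

It is convenient to normalize messages at the true spin of their head. Let
$$m_e^r=\mu_e^r/\mu_e^r(\SI_{v(e)}),\qquad\hat m_e^{r,t}=\hat\mu_e^{r,t}/\hat\mu_e^{r,t}(\SI_{v(e)}).$$
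The Euclidean norm of $\hat m^{r,t}_e-m^r_e$ is within a factor $C$ of $|H_e^{r,t}|$. Belief Propagation is exact on trees. So Lemma~\ref{LemGibbs} shows that if $P_r(e)$ is generic, then
\begin{equation}\label{eqCond}
\hat m_e^{r,t}=\E[\varphi_e\mid\cG_t,\SI_{v(e)}]+o(1).
\end{equation}
We deduce that further iterations cannot remove the surplus.

\begin{proposition}\label{PropMono}
We have $\E X_T\le C\,\E\|H^{R+j,T}\|^2+C\,\E\|\ln\mu^{R+j}-\ln\mu^R\|^2+o(1)$.
\end{proposition}
\begin{proof}
Put $x_e=\hat m_e^{R,T}-m_e^R$, $y_e=\hat m_e^{R+j,T}-m_e^R$ and $z_e=\varphi_e-m_e^R$. By (\ref{eqCond}) the process $\hat m_e^{R,t}-m_e^R$ is uniformly close to a martingale in $t$. Doob's inequality gives $\E X_T\le C\av{x\cdot x}+o(1)$.

Define $\tilde x_e$ like $x_e$, but start the iteration from $\tilde\nu^T$. Then $\tilde x-x$ is $o(1)$ on average by Proposition~\ref{PropRS}. Suppose that $P_{R+j}(e)$ is generic, and let $f=(b,u)$ lie $R$ steps upstream of $e$. Then $b$ is an inner constraint, and its owner has no other constraint that meets $U$. Thus $\tilde\nu_f^T$, up to a scalar, does not depend on the spins in $U$. It follows that $\tilde x_e$ is measurable with respect to $\SI_{v(e)}$ and the $\sigma$-algebra $\cG_T$ of $P_{R+j}(e)$. We apply (\ref{eqCond}) first with $r=R$ and then with $r=R+j$. Up to errors $o(1)$ this gives
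$$\av{x\cdot x}=\av{x\cdot z}=\av{\tilde x\cdot z}=\av{\tilde x\cdot y}=\av{x\cdot y}.$$
Hence $\av{x\cdot x}\le\av{y\cdot y}+o(1)$. The assertion follows because $y=(\hat m^{R+j,T}-m^{R+j})+(m^{R+j}-m^R)$.
\end{proof}

From here on we abbreviate $H^i=H^{R+i,T}$ for $0\le i\le j$. For $e=(a,v)$ the recursion (\ref{eqBP}) reads, modulo constants,
\begin{equation}\label{eqF}
H_e^{i+1}=F^i_e(H^i),\qquad F^i_e(x)(\omega)=\ln\E_\omega\exp\sum_{f\prec e}x_f(\tau_{v(f)}).
\end{equation}
Here $\E_\omega$ averages over $\tau\in\Omega^{\partial a}$ with $\tau_v=\omega$, weighted by the summands in (\ref{eqBP}) for $r=R+i$. Let $B^i_e(x)(\omega)=\sum_{f\prec e}\E_\omega x_f(\tau_{v(f)})$ be the derivative of $F^i_e$ at zero. Fact~\ref{FactB} and Hoeffding's lemma give
\begin{equation}\label{eqLip}
|F_e^i(x)-F_e^i(x')|\le\theta\sum_{f\prec e}|x_f-x_f'|,\qquad|F^i_e(x)-B^i_e(x)|\le\Bigl(\sum_{f\prec e}|x_f|\Bigr)^2.
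\end{equation}
We compare $H^i$ with the linear evolution
$$Y_e^0=\hat m_e^{R,T}/m_e^R-1,\qquad Y_e^{i+1}=B_e^i(Y^i).$$
Since $H^0_e=\ln(1+Y^0_e)$ modulo constants and $Y^0_e(\SI_{v(e)})=0$, we have
\begin{equation}\label{eqY0}
|Y_e^0|\le C|H_e^0|,\qquad|H_e^0-Y_e^0|\le C|Y_e^0|^2.
\end{equation}
Although the protocol is arbitrary, the vectors $Y_f^0$ add up like uncorrelated noise.

\begin{proposition}\label{PropOrth}
For $0\le i\le j$ we have $\E\|Y^i\|^2\le\frac Cn\E\sum_f\chi_i^R(v(f))|Y_f^0|^2+o(1)$, where edges whose ball of radius $j$ is not a tree are omitted from the sum.
\end{proposition}
\begin{proof}
Suppose that $P_{R+i}(e)$ is generic, and let $f\ne f'$ lie $i$ steps upstream of $e$. Let $\cT$ record the patch as a randomly ordered rooted tree with its stubs, weight functions and seeds, together with the spins of its variables within distance $i$ of $v(e)$. Given these spins, the branches upstream of $f$ and $f'$ are independent under (\ref{eqGibbs}). So, up to $o(1)$,
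$$\E[\varphi_f(\omega)\mid\cG_T,\cT]=\hat m_f^{R,T}(\omega),\qquad
\E[\varphi_f(\omega)\varphi_{f'}(\omega')\mid\cG_T,\cT]=\hat m_f^{R,T}(\omega)\,\hat m_{f'}^{R,T}(\omega').$$
By Fact~\ref{FactLocal}, if we condition on $\cT$ alone, then the same identities hold with $m^R$ in place of $\hat m^{R,T}$, up to errors that are $o(1)$ on average. Since $m_f^R$ and $m_{f'}^R$ are functions of $\cT$, the tower property shows that $\E[Y_f^0(\omega)Y_{f'}^0(\omega')\mid\cT]$ is $o(1)$ on average.

Now $Y_e^i=\sum_fB_{e,f}Y_f^0$, where $f$ ranges over the edges $i$ steps upstream. The matrix $B_{e,f}$ is a function of $\cT$. It is the derivative of the propagation along the path from $f$ to $e$, so $|B_{e,f}x|\le\kappa^R(v(f),v(e))|x|$ by Fact~\ref{FactB}. Expand the square of $Y_e^i$ in a Euclidean norm on $\RR^\Omega$ modulo constants. The cross terms contribute $o(1)$. Summing the diagonal terms over $e$ gives the assertion.
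\end{proof}

\section{Proof of Theorem~\ref{ThmMain}}\label{SecMain}

\subsection{Contraction}
\noindent{\em We keep the setting of Section~\ref{SecProt} and assume that $\eps$ and $\gamma$ are as in Proposition~\ref{PropStab}.}

\medskip
Linear stability alone does not control the surplus, because the protocol may concentrate it on a few edges where it is large. We handle these edges by Lemma~\ref{LemForest}. With $D$ from Fact~\ref{FactLocal} put
$$K=\gamma^{-j/18},\qquad Q=D^{3j},\qquad\delta=\bigl(\gamma^je^{-C_0j}Q^{-5}\bigr)^2.$$

\begin{proposition}\label{PropContr}
If $j$ is large enough and $R$ is large enough in terms of $j$, then $\E\|H^j\|^2\le\gamma^{j/3}\delta+o(1)$.
\end{proposition}
\begin{proof}
{\em Step 1: atypical neighborhoods.} Call a variable $v$ {\em good} if its ball of radius $10j$ is a tree, $N_{j+1}(v)\le Q$, its degree is at most $K$, and
$$\chi_i^r(v)\le K\gamma^i\qquad\text{for all }0\le i\le j\text{ and }R\le r\le R+j.$$
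Let $n\to\infty$ and then $R\to\infty$. By Fact~\ref{FactLocal}, Proposition~\ref{PropStab} and Markov's inequality, the limiting probability that $v$ is not good is at most $C_q(jK^{-q}+D^{-qj})$ for every $q$. Since $\ln(1/\delta)$ is linear in $j$, we can choose $q$, then $j$ and then $R$ so large that this probability is below $\delta^6$. By Cauchy--Schwarz,
\begin{equation}\label{eqNotGood}
\frac1n\E\sum_{v\text{ not good}}N_{j+1}(v)^2\le C\delta^2+o(1).
\end{equation}

For $0\le i\le j$ call the pair $(e,i)$ {\em clean} if all variables within distance $i$ of $v(e)$ are good. The {\em cone} of $(e,i)$ consists of the pairs $(f,s)$ with $0\le s\le i$ and $f$ lying $i-s$ steps upstream of $e$. The cone of a clean pair is a tree of at most $Q$ clean pairs. Conversely, for each $i$ a clean pair lies in the cone of at most $Q$ clean pairs $(e,i)$. By (\ref{eqNotGood}), the pairs that are not clean contribute at most $C\delta^2+o(1)$ to $\E\|H^j\|^2$. {\em All sums below are over clean pairs.}

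By Lemma~\ref{LemStop}, Proposition~\ref{PropOrth}, (\ref{eqY0}) and (\ref{eqNotGood}), for large $L$ and $n$ we have
\begin{equation}\label{eqLin}
\E\|Y^i\|^2\le CK\gamma^i\delta\qquad(0\le i\le j).
\end{equation}
Let $\mathcal E$ be the event that $X_T\le3\delta$ and that the conclusion of Lemma~\ref{LemForest} holds. It has probability $1-o(1)$.

\smallskip
{\em Step 2: the nonlinear terms.} Let $\xi_e^0=|H_e^0-Y_e^0|$ and $\xi_e^i=(\sum_{f\prec e}|Y_f^{i-1}|)^2$ for $i\ge1$. By (\ref{eqLip}) and induction,
\begin{equation}\label{eqDuh}
|H_e^i-Y_e^i|\le\sum_{(f,s)\text{ in the cone of }(e,i)}\theta^{i-s}\xi_f^s.
\end{equation}
A clean pair with $i\ge1$ has at most $kK$ predecessors, and an edge with a good head has at most $kK$ successors. Thus (\ref{eqY0}) and (\ref{eqLin}) give
\begin{equation}\label{eqXi}
\frac1n\E\sum_e\xi_e^i\le CK^3\gamma^i\delta.
\end{equation}
We also need a crude bound that holds pointwise. We have $\xi_e^i\le CQ\sum_f|H_f^0|^2$, where $f$ ranges over the edges $i$ steps upstream of $e$. So on $\mathcal E$, for large $j$,
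$$\sum_{i,e}\xi_e^i\le CjQ^2\delta n\le Q^3\delta n.$$
Call a clean pair {\em active} if $\xi_e^i>\sqrt\delta$. On $\mathcal E$ there are at most $Q^3\sqrt\delta\,n$ active pairs. Split the right hand side of (\ref{eqDuh}) into the contribution $\alpha_e^i$ of the active pairs and the contribution $\beta_e^i$ of the others. Then $\beta_e^i\le Q\sqrt\delta$ and $\sum_e\beta_e^i\le Q^4\delta n$. Consequently,
\begin{equation}\label{eqBeta}
\frac1n\sum_e(\beta_e^i)^2\le Q^5\delta^{3/2}\le\gamma^j\delta\qquad\text{on }\mathcal E.
\end{equation}
Since $|H_e^i|\le C$, the bound (\ref{eqDuh}) implies
\begin{equation}\label{eqSplit}
|H_e^i|^2\le C\bigl(|Y_e^i|^2+(\beta_e^i)^2+\alpha_e^i\bigr).
\end{equation}

\smallskip
{\em Step 3: three classes of pairs.} An {\em active path} to a clean pair $(e,i)$ is a sequence $e_s\prec\cdots\prec e_i=e$ with $(e_s,s)$ active. We view it as a path in the bipartite graph, from the constraint node of $e_s$ to the head of $e$. Let $\Gamma$ be the union of all active paths. On $\mathcal E$ it has at most $Q^4\sqrt\delta\,n\le e^{-C_0j}n$ nodes. All its variables are good, so it has no cycle of length at most $20j$. Lemma~\ref{LemForest} provides a set of {\em cut edges} whose deletion leaves a forest. Root each tree of this forest, and call a step {\em upward} if it leads towards the root.

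A clean pair is of {\em class 2} if no active path to it contains a cut edge. It is of {\em class 1} if in addition all steps of all these paths are upward. Every clean pair is of {\em class 3}. We claim the following for $c=2,3$ and $i\ge1$.
\begin{quote}
If $(e,i)$ is of class $c$, then all pairs $(f,i-1)$ with $f\prec e$ are of class $c$, and at most one of them is not of class $c-1$.
\end{quote}
The first assertion holds because an active path to $(f,i-1)$ extends to one to $(e,i)$. For the second, let $c=2$, $e=(a,v)$ and $f=(b,u)$. Once a path in a rooted forest has taken a downward step, all its later steps are downward. So if $(f,i-1)$ is not of class 1, then $u$ is the parent of $a$ and $b$ is the parent of $u$. This determines $f$. Now let $c=3$. Active paths to two different predecessors of $e$ are edge-disjoint, because the cone is a tree. If both contained a cut edge, then two distinct cut edges would be joined in $\Gamma$ by a path of length at most $4j$. This proves the claim.

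\smallskip
{\em Step 4: summation.} Let
$$E_c(i)=\frac1n\E\Bigl[\mathbf 1_{\mathcal E}\sum_{e:\,(e,i)\text{ of class }c}|H_e^i|^2\Bigr].$$
An active pair has at most one upward continuation of each length. Hence the sum of $\alpha_e^i$ over the pairs of class 1 is at most $\sum_{s\le i}\theta^{i-s}\sum_f\xi_f^s$. As $\theta\le\gamma$, the bounds (\ref{eqLin}), (\ref{eqXi}), (\ref{eqBeta}) and (\ref{eqSplit}) give
\begin{equation}\label{eqE1}
E_1(i)\le CjK^3\gamma^i\delta.
\end{equation}

Next let $(e,i)$ be of class $c\in\{2,3\}$. Starting from $e_i=e$, move to the predecessor that is not of class $c-1$ for as long as there is one and the time index is positive. This produces a path $e_{s_0}\prec\cdots\prec e_i$. The vector $H_e^i$ is computed by (\ref{eqF}) from the side inputs $H_f^{s-1}$, where $f\prec e_s$ lies off the path, and from $H_{e_0}^0$ if $s_0=0$. All side inputs belong to pairs of class $c-1$.

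If all these inputs are set to zero, then the output is zero. Switch them on in the order of increasing $s$. Those at stage $s$ change the vector on $e_s$ by at most the sum of their norms. The later side inputs are still zero at that point, so the change travels to $e$ through the unperturbed matrix (\ref{eqM}). With $\kappa_s=\kappa^{R+s}(v(e_s),v(e))$, Fact~\ref{FactB} therefore yields
$$|H_e^i|\le\mathbf 1\{s_0=0\}\,\kappa_0|H^0_{e_0}|+\sum_{s=\max(s_0,1)}^i\kappa_s\sum_{f\prec e_s\text{ off the path}}|H_f^{s-1}|.$$
There are at most $CjK$ terms. Apply Cauchy--Schwarz and sum over $e$. Each $f$ has at most $kK$ successors $e_s$. For a given $e_s$, the sum of $\kappa_s^2$ over $e$ is at most $\chi_{i-s}^{R+s}(v(e_s))\le K\gamma^{i-s}$. Hence
$$E_c(i)\le CjK^3\Bigl(\gamma^i\delta+\sum_{s=1}^i\gamma^{i-s}E_{c-1}(s-1)\Bigr).$$
Starting from (\ref{eqE1}) and applying this twice, we find $E_3(j)\le Cj^5K^9\gamma^j\delta=Cj^5\gamma^{j/2}\delta$. Thus $\E\|H^j\|^2\le Cj^5\gamma^{j/2}\delta+C\delta^2+o(1)$, which implies the assertion for large $j$.
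\end{proof}

\subsection{Completion of the proof}
By Jensen's inequality, conditioning on more information can only increase the left hand side of (\ref{eqMain}). We may therefore add seeds that the protocol ignores. Thus it suffices to prove (\ref{eqMain}) with $\BP_\Phi(\eps)$ on the right, for those $\eps$ to which Proposition~\ref{PropStab} applies. We may also reveal and fix all random coins, so that the protocol is deterministic. If there are at least $L$ players, then we can merge them into $L$ groups, each of which receives a share in $[1/(2L),2/L]$. Hence it suffices to work in the setting of Section~\ref{SecProt} with one sufficiently large $L$, and then to take $L_0=L$ and $c=1/L$. Finally, by uniform approximation we may assume that $\Phi$ is smooth.

Take $j$ large. Then take $R$ so large that Proposition~\ref{PropContr} applies and $\E\|\ln\mu^{R+j}-\ln\mu^R\|^2\le\gamma^j\delta+o(1)$. This is possible because the messages converge on $\TT$. Propositions~\ref{PropMono} and~\ref{PropContr} give $\E X_T\le C\gamma^{j/3}\delta+o(1)$. By Lemma~\ref{LemStop} and Markov's inequality, $\pr[T<N]\le C\gamma^{j/3}+o(1)$. Consequently,
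\begin{equation}\label{eqEnd}
\E\|H^{R,N}\|^2\le C\gamma^{j/3}+o(1).
\end{equation}

Let $v$ be a uniformly random variable and let $\zeta=\pr[\SI_v=\,\cdot\mid\cF_N,(\SI_u)_{u\ne v}]$. The left hand side of (\ref{eqMain}) is at most $\E\,\Phi(\zeta)$. Define two further probability vectors by
$$\tilde\zeta\propto h_v\prod_{a\in\partial v}\tilde\nu^N_{a\to v},\qquad\hat\zeta\propto h_v\prod_{a\in\partial v}\hat\mu^{R,N}_{a\to v}.$$
If $v$ is not a seed, then $\zeta(\omega)$ is proportional to $p(\omega)e^{-\Lambda(\SI^{v\gets\omega})}\prod_lZ_{l,N}(\SI^{v\gets\omega})$. So with probability $1-o(1)$ the vector $\zeta$ is within $o(1)$ of the normalization of $h_v\prod_a\nu^N_{a\to v}$. By Proposition~\ref{PropRS}, $\zeta-\tilde\zeta$ is $o(1)$ on average.

If $P_R(v)$ is generic, then $\tilde\zeta$ is $\cG_N$-measurable, as in the proof of Proposition~\ref{PropMono}. Moreover, $\hat\zeta$ is then the law of $\SI_v$ given $\cG_N$ up to $o(1)$, by Lemma~\ref{LemGibbs}. Let $\mathbf e$ be the indicator vector of $\SI_v$. By convexity,
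\begin{align*}
\E\,\Phi(\hat\zeta)&\ge\E\,\Phi(\tilde\zeta)+\E\bigl[\nabla\Phi(\tilde\zeta)\cdot(\hat\zeta-\tilde\zeta)\bigr]
=\E\,\Phi(\tilde\zeta)+\E\bigl[\nabla\Phi(\tilde\zeta)\cdot(\mathbf e-\tilde\zeta)\bigr]+o(1)\\
&=\E\,\Phi(\zeta)+\E\bigl[\nabla\Phi(\zeta)\cdot(\mathbf e-\zeta)\bigr]+o(1)=\E\,\Phi(\zeta)+o(1).
\end{align*}
The total variation distance of $\hat\zeta$ and $\mu_v^R$ is at most $\sum_{a\in\partial v}|H_{a\to v}^{R,N}|$. By (\ref{eqEnd}) its mean is at most $C\gamma^{j/6}+o(1)$. Since $\E\,\Phi(\mu_v^R)\le\BP_\Phi(\eps)+o(1)$, we conclude that
$$\E\,\Phi(\zeta)\le\BP_\Phi(\eps)+C_\Phi\gamma^{j/6}+o(1).$$
Choosing $j$, then $R$, then $L$ and finally $n_0$ large enough proves Theorem~\ref{ThmMain}.\qed

\section{Proofs of the corollaries}\label{SecCor}

\begin{proof}[Proof of Corollary~\ref{CorComm}]
If $b<\BP_w(\eps)$, then a bounded number of iterations of (\ref{eqBP}) with bounded precision attains score $b$. Here we may give up on the small fraction of variables whose neighborhood contains a degree above a large constant. In each iteration every player announces, for each variable, the rounded product of the messages that his constraints send to it. This allows all players to carry out the next iteration, and it costs $O(Ln)$ bits.

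For the second statement, the lower bound is Theorem~\ref{ThmMain} with the function $\Phi$ associated with $w$. For the upper bound the players write down $\G$, and they abort in the unlikely event that it has more than $Cn$ constraints.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorStream}]
For the upper bound, store the rounded messages of each constraint under its position in the stream, and store the rounded product of the incoming messages at each variable. This takes $O(n)$ bits, and each iteration takes one pass.

For the lower bound, generate the random order by giving each constraint a uniform time in $[0,1]$. Let player $l$ hold the constraints with times in $[(l-1)/L,l/L)$. The players simulate the algorithm by writing its memory on the board whenever the stream passes from one of them to the next. At the end each of them announces the outputs produced while he was in charge. This protocol has length at most $LPS+O(Ln)$, and Theorem~\ref{ThmMain} applies with $L=L_0$.
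\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorKS}]
Take $\Phi(\mu)=\sum_\omega\mu(\omega)\ln(\mu(\omega)/p(\omega))$. Since the spins are independent, the chain rule gives
$$I(\SI;\Pi,\cS)\le\sum_vI\bigl(\SI_v;\Pi,\cS,(\SI_u)_{u\ne v}\bigr).$$
The right hand side is $n$ times the left hand side of (\ref{eqMain}), and it can only increase if we add seeds. In view of Theorem~\ref{ThmMain} and the protocol in the proof of Corollary~\ref{CorComm}, it remains to show that $\BP_\Phi(0+)$ is positive in case (i) and zero in the other cases.

Suppose that $d\lambda^2>1$. Let $g$ be an eigenvector of the stochastic matrix with eigenvalue $\lambda'=\pm\lambda$. Consider the sum of $\eps^{-1}(d\lambda')^{-r}g(\SI_u)$ over the seeds $u$ in generation $r$ of $\TT$. Its mean given $\SI_o$ is $g(\SI_o)$, and its second moment is at most $C'(1+\eps^{-1}(d\lambda^2)^{-r})$ with $C'$ independent of $\eps$ and $r$. Letting $r\to\infty$, we see that $\BP_\Phi(\eps)$ is bounded away from zero uniformly in $\eps>0$.

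For the remaining cases let $x_r=\E\sum_\omega(\mu_o^r(\omega)-p(\omega))^2/p(\omega)$, which is at least $\E\,\Phi(\mu_o^r)$. The root has $\mathrm{Po}(d)$ branches, independently of its spin. Let $\ell(\omega)$ be the likelihood ratio of the observations in one branch given $\SI_o=\omega$, relative to their unconditional law. Under that law $\ell$ has mean one, and its entries lie between two positive constants. The quantity $y=\E\,\mathrm{Var}_p(\ell)$ is at most $\lambda^2x_r$ in the block model, by reversibility. For noisy $k$-XOR it equals $\beta^2x_r^{k-1}$.

An unseeded root with $s$ branches contributes
$$\E\left[\frac{\mathrm{Var}_p(\ell_1\cdots\ell_s)}{\E_p(\ell_1\cdots\ell_s)}\right]$$
to $x_{r+1}$, where the $\ell_i$ are independent copies of $\ell$. This expression is $0$ for $s=0$ and $y$ for $s=1$. Its second difference in $s$ is at most $e^{O(s+1)}y^2$, by a second order Taylor expansion in each of two of the $\ell_i$ around their mean. So it is at most $sy+e^{O(s+1)}y^2$. Averaging over $s$, we obtain
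$$x_{r+1}\le dy+O(y^2)+\eps|\Omega|,\qquad x_0\le\eps|\Omega|,$$
with implied constants independent of $\eps$. If $d\lambda^2<1$, or in the XOR case with $k\ge3$, induction gives $x_r=O(\eps)$ for all $r$ once $\eps$ is small. Hence $\BP_\Phi(0+)=0$.
\end{proof}

\end{document}
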